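# Free weak ω-categories from cones, links and thin simplices

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All ω-categories are strict. Let $N$ be the complicial nerve, $c$ its left adjoint, and $\eta_X\colon X\to NcX$ the unit. An ordinary simplicial set is marked by its degenerate simplices only, so $c\Delta[n]$ is the oriental $\mathcal O_n$. *Anodyne* means inner complicial anodyne in Maehara's sense, without closure under retracts. If $\eta_X$ is a weak equivalence in Verity's model structure, then the free strict ω-category on $X$ is also the free weak one.

### Previous results

* Maehara [Ma] proved that $\eta_{\Delta[n]}$ is anodyne.
* Gagna, Ozornova and Rovelli [GOR] treated the cone $NA\star\Delta[0]$ for strong Steiner $A$. Ozornova and Rovelli [OR] treated the suspension of $NA$. Loubaton [Lo, §2.3.3] proved that the weak cone on a gaunt ω-category is strict.
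* In the model of $\Theta$-spaces, Campion [Ca] proved that torsion-free complexes are weakly free. Chanavat [Ch] proved this for directed complexes with frame-acyclic molecules, which include all semi-simplicial sets.
* Maehara's last remark leaves open the case of the thin simplex $\Delta[n]_t$. Gepner and Heine [GH, §1.5] state this case as a conjecture for complicial spaces.

### New results

Call a regular subset $B\subset X$ a *sieve* if it contains every simplex whose last vertex lies in $B$.

**Theorem A.** *Let $C$ be any ω-category, possibly empty, and let $X$ be a marked simplicial set containing $NC$ as a sieve. Suppose that every nondegenerate simplex $x\notin NC$ is unmarked and, if $\dim x\ge2$, has nondegenerate faces $d_0x$ and $d_1x$. Then $\eta_X$ is anodyne.*

Maehara's theorem is the case $C=\varnothing$, $X=\Delta[n]$. With $C=\varnothing$, Theorem A covers all semi-simplicial sets, and also the barycentric subdivision of every simplicial set. It goes beyond Chanavat's semi-simplicial theorem in three ways: the base $C$ is arbitrary, degenerate faces are allowed, and the equivalence is given by explicit inner horn fillings. (The papers [Ca, Ch] also treat non-simplicial shapes, which I do not.) Some hypothesis on faces is necessary: for $X=\Delta[2]/\partial\Delta[2]$, it is well known that $NcX$ is a $K(\mathbb Z,2)$.

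**Theorem B.** *For every ω-functor $f\colon A\to C$, the unit of the mapping cone $M(f)=NC\cup_{NA}(NA\star\Delta[0])$ is anodyne.*

The case $f=\mathrm{id}$ removes the Steiner hypothesis from [GOR]. The case where $C$ is a point is the suspension theorem of [OR]. Theorems A and B are both instances of a criterion in terms of links, Theorem 5.3.

**Theorem C.** *Let $\mathcal O_n^t=c\Delta[n]_t$ be the oriental with its top cell collapsed. For $n\ge1$, the map $\Delta[n]_t\to N\mathcal O_n^t$ is a weak equivalence in Verity's model structure.*

*Moreover, regard this map as a map of presheaves of spaces on the category of all $\Delta[m]$ and $\Delta[m]_t$. For $n\geq2$ it is inverted by the localisation at the inner horn and thinness extensions. For $n=1$ it is a retraction of the outer horn $\Delta[0]\to\Delta[1]_t$.*

This answers Maehara's question and gives the local equivalence conjectured by Gepner and Heine.

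The last result concerns the Thomason model structures conjectured by Ara and Maltsiniotis [AM14]. To my knowledge they were known only for $n\le 2$. Markings are forgotten in this statement.

**Theorem D.**

1. *For every $k\ge1$, the functor $\mathrm{Ex}^kN$ creates the weak equivalences and fibrations of a model structure on ω-categories, and is a right Quillen equivalence to simplicial sets.*
2. *The same holds for $n$-categories, for every finite $n\geq1$, with $k=2$.*

The notions of level and of pairing below come from Maehara's proof, which builds on Steiner [St07]. The main new step expresses them through idempotent endofunctors of the orientals. These act on every nerve, so no basis is needed.

## 2. Preliminaries

"Thin" means marked, and a subset is *regular* if it carries the induced marking. We write $x(i)$, $x(i,j)$ and $x|_{[i,j]}$ for a vertex, an edge and an interval face of a simplex $x$. Composition along objects is written $u*v$, in diagrammatic order.

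An $m$-simplex $w$ is *$k$-admissible*, for $0<k<m$, if all its faces containing $k-1,k,k+1$ are thin. The anodyne maps are generated under coproducts, pushouts and transfinite composition by two families:

* *horn extensions*, which adjoin a $k$-admissible simplex along its $k$-th horn;
* *thinness extensions*, which mark $d_kw$ when $w$ is $k$-admissible and $d_{k\pm1}w$ are thin.

We use the following known facts.

**(V)** [V1, Theorem 266] The functor $N$ is fully faithful. Its essential image consists of the *complicial sets*: the objects that have unique extensions along anodyne maps and whose thin edges are degenerate.

Thus $\eta_X$ is the reflection into complicial sets, and it commutes with order reversal $X\mapsto X^{\rm op}$. Any anodyne map from $X$ to a complicial set is isomorphic to $\eta_X$.

**(J)** Write $\top=\Delta[0]$. The thin simplices of the cone $L\star\top$ are the degenerate ones, together with $y$ and $y\star\top$ for $y$ thin in $L$. The functor $-\star\top$ preserves anodyne maps [V2, Observation 40].

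**(S)** [St04, St07] For $P\subset\Delta[m]$, the normalised chain complex $\mathrm{Ch}\,P$ has a strongly loop-free unital basis. Steiner's ω-category $\nu\,\mathrm{Ch}\,P$ is freely generated by its atoms, and $\mathcal O_m=\nu\,\mathrm{Ch}\,\Delta[m]$. Its cells are tables of nonnegative chains $z_i^\pm$, almost all zero, with $\partial z_{i+1}^\pm=z_i^+-z_i^-$ and with $z_0^\pm$ of augmentation $1$.

The ω-functors between these ω-categories are the chain maps that preserve augmentation and nonnegative chains. A $k$-face occurs in the $k$-source (respectively $k$-target) of the top atom of $\mathcal O_m$ exactly when it is an odd (respectively even) face of every $(k+1)$-face containing it.

**(H)** Let $\Sigma A$ be the ω-category with objects $0,1$ and only nontrivial hom $\Sigma A(0,1)=A$. Collapsing the face $[0,p]$ of $\mathcal O_{p+1}$ gives $\Sigma\mathcal O_p$, naturally in $[p]$. Indeed, by (S), the assignment $\beta\star(p+1)\mapsto\Sigma\beta$ matches the remaining atoms; see also [OR].

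So the $p$-simplices of $N(D(a,b))$ are the $(p+1)$-simplices of $ND$ that are constant at $a$ on $[0,p]$ and end at $b$. Thinness agrees for $p\ge1$.

### Pairings

The following device is standard; compare [Mo]. A *pairing* on a regular inclusion $X\subset Z$ is a partition of the nondegenerate simplices of $Z\setminus X$ into pairs $(w,d_kw)$, each with a specified $0<k<\dim w$, such that:

* **(P1)** $w$ is $k$-admissible.
* **(P2)** If $d_kw$ is thin, so are $d_{k\pm1}w$.
* **(P3)** There is no infinite sequence of pairs in which each is a successor of the previous one. Here $(w',d_{k'}w')$ is a *successor* of $(w,d_kw)$ if $d_{k'}w'=d_iw$ for some $i\ne k$.

**Lemma 2.1.** *An inclusion with a pairing is anodyne.*

*Proof.* Each pair has finitely many successors. By (P3) and König's lemma, the sequences of successors starting at a pair have a maximal length, which we call its height.

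Adjoin the pairs in lexicographic order of $(\dim w,\text{height})$. Suppose we reach $(w,d_kw)$ with $\dim w=m$. All simplices of dimension at most $m-2$ are present, as are the first members of dimension $m-1$ and all successors of this pair. So the $k$-th horn of $w$ is present, while $w$ and $d_kw$ are not. Adjoin them using (P1). If $d_kw$ is thin in $Z$, mark it using (P2). ∎

Call $X$ *coherent* if $\eta_X$ is a regular inclusion admitting a pairing. Every nerve is coherent.

## 3. Closure operators

Let $Z$ be a marked simplicial set with a map of underlying simplicial sets $Z\to\Delta[1]$. The vertices of a simplex over $0$ form its *head*, and those over $1$ form its *tail*. A simplex has *type* $(r,q)$, where $r,q\ge0$, if its head is $[0,r-1]$ and its tail is $[r,r+q]$.

A *closure system* consists of type-preserving operators $e_\ell$, for $0\le\ell\le r$, on the simplices of each type $(r,q)$, subject to three axioms.

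* **(E1)** $e_r=1$ and $e_ke_\ell=e_{\min(k,\ell)}$.
* **(E2)** For $i<\ell$ we have $d_ie_\ell=e_{\ell-1}d_i$ and $s_ie_\ell=e_{\ell+1}s_i$. For $i\ge\ell$ we have $s_ie_\ell=e_\ell s_i$ and, if $i\neq r$, also $d_ie_\ell=e_\ell d_i$.
* **(E3)** For $1\le\ell\le r$, the simplex $h_\ell x:=e_\ell s_{\ell-1}x$ is $\ell$-admissible. If $x$ is thin, so are $d_{\ell\pm1}h_\ell x$.

The *level* of $x$ is the least $\ell$ with $e_\ell x=x$.

**Lemma 3.1.** *For every ω-functor $D\to[1]$, the nerve $ND$ has a closure system, natural in $D$ over $[1]$. Any two simplices of types $(r,0)$ and $(0,q)$, the first ending where the second begins, are the restrictions $x|_{[0,r]}$ and $x|_{[r,r+q]}$ of a unique simplex $x$ of level zero.*

*Proof.* Put $m=r+q$. Define operators $[m]\to[m]$ by
$$\pi(i)=\min(i,r),\qquad \kappa_\ell(i)=\begin{cases}r&\text{if }\ell\le i\le r,\\ i&\text{otherwise.}\end{cases}$$
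They are commuting idempotents, with $\kappa_r=1$ and $\kappa_k\kappa_\ell=\kappa_{\min(k,\ell)}$. Consider the augmentation-preserving chain map
$$E_\ell=\pi+\kappa_\ell-\pi\kappa_\ell=\pi+(1-\pi)\kappa_\ell .$$
It fixes every face fixed by $\pi$ or by $\kappa_\ell$. In particular it fixes each face $\beta$ with at most one vertex $\ge\ell$. For any other face $\beta$, we have $\pi\kappa_\ell\beta=0$ in normalised chains, so $E_\ell\beta=\pi\beta+\kappa_\ell\beta\ge0$. By (S), $E_\ell$ is an endofunctor of $\mathcal O_m$. Set $e_\ell x=x\circ E_\ell$.

The second formula for $E_\ell$ gives (E1).

For (E2), let $\gamma$ be a simplicial operator that preserves heads, tails and the first tail vertex. Then $\pi\gamma=\gamma\pi$ and $\kappa_\ell\gamma=\gamma\kappa_{\ell'}$, where $\ell'=|\gamma^{-1}[0,\ell-1]|$. Hence $E_\ell\gamma=\gamma E_{\ell'}$, as required.

For (E3), write $h_\ell x=x\circ\sigma_{\ell-1}E_\ell$, where $\sigma_{\ell-1}$ is the codegeneracy. The term $\sigma_{\ell-1}\pi$ identifies $\ell-1$ with $\ell$. The other two terms identify $\ell$ with $\ell+1$. So $\sigma_{\ell-1}E_\ell$ kills every face containing these three vertices, which proves admissibility. If $x$ is thin, it sends all $m$-cells of $\mathcal O_m$ to identities. Each $d_ih_\ell x$ is an $m$-simplex factoring through $x$, so it is thin.

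Finally, $E_0$ retracts $\mathrm{Ch}\,\Delta[m]$ onto the chains of the union of the faces $[0,r]$ and $[r,m]$. By (S), it retracts $\mathcal O_m$ onto the pushout $\mathcal O_r\cup_{\mathcal O_0}\mathcal O_q$. This gives the last assertion. ∎

**Lemma 3.2.** *In any closure system, the nondegenerate simplices of positive level can be partitioned into pairs satisfying (P1)–(P3). The two members of a pair have the same $q$.*

*Proof.* Axioms (E1) and (E2) give
$$d_\ell h_\ell=e_\ell,\qquad d_{\ell-1}h_\ell=e_{\ell-1},\qquad h_\ell e_\ell=h_\ell,\qquad h_\ell e_{\ell-1}=e_{\ell-1}h_\ell .$$
Call a simplex *upper* if it has level $\ell\ge1$ and lies in the image of $h_\ell$. Suppose $e_\ell x=x$. Then $w=h_\ell x$ satisfies $d_\ell w=x$ and $e_\ell w=w$, and $w$ is fixed by $e_{\ell-1}$ exactly when $x$ is. Hence $h_\ell$ is a bijection from the simplices of level $\ell$ onto the upper simplices of level $\ell$, with inverse $d_\ell$.

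Let $x$ have level $\ell\geq1$. We claim that $w=h_\ell x$ is degenerate exactly when $x$ is degenerate or upper. The "if" direction follows from
$$h_\ell s_j=s_jh_{\ell-1}\ \ (j<\ell-1),\qquad h_\ell s_j=s_{j+1}h_\ell\ \ (j\ge\ell-1),\qquad h_\ell h_\ell=s_\ell h_\ell .$$
Conversely, suppose that $w$ is in the image of $s_j$.

* If $j\ne\ell-1,\ell$, then $x=d_\ell w$ is degenerate.
* If $j=\ell-1$, then $x=d_{\ell-1}w=e_{\ell-1}x$, contrary to its level.
* If $j=\ell$, then $\ell+1$ is in the head of $w$, because $\ell$ is. So $x=d_{\ell+1}w=h_\ell d_\ell x$ is upper.

This proves the claim. Hence the pairs $(h_\ell x,x)$, with $x$ nondegenerate, not upper and of level $\ell\geq 1$, form the required partition. Axiom (E3) gives (P1) and (P2).

For (P3), consider $d_iw$ with $i\ne\ell$. If $i$ is in the tail, the tail becomes shorter. If $i<\ell$, then $d_iw$ has level less than $\ell$. If $i>\ell$ is in the head, then $d_iw=h_\ell d_{i-1}x$ is upper or has level less than $\ell$. So passing to a successor strictly decreases $(q,\ell)$ in lexicographic order. ∎

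## 4. Mapping cones: proof of Theorem B

Let $v$ be a vertex of a marked simplicial set $Z$. The $m$-simplices of the slice $Z_{/v}$ are the $(m+1)$-simplices $z$ of $Z$ ending at $v$. Such a simplex is thin when both $z$ and $d_{m+1}z$ are thin in $Z$. Maps $L\to Z_{/v}$ correspond to maps $L\star\top\to Z$ sending $\top$ to $v$.

If $Z$ is complicial, so is $Z_{/v}$. Unique extensions come from (J). A thin edge of $Z_{/v}$ is a thin triangle $z$ with $d_2z$ degenerate, and it equals $s_0d_0z$ by uniqueness of horn fillers.

Given $f\colon A\to C$, we can therefore form the complicial set
$$W(f)=N\Sigma A\times_{N\Sigma C}(N\Sigma C)_{/1}.$$
This definition is suggested by Loubaton's description of cones as slices of suspensions [Lo].

An $m$-simplex of $W(f)$ is a pair $(y,z)$, where $y\in(N\Sigma A)_m$, the simplex $z\in(N\Sigma C)_{m+1}$ ends at $1$, and $d_{m+1}z=fy$. It is thin exactly when $y$ and $z$ are. Define its head and tail to be those of $y$. If the tail is nonempty, put
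$$e_\ell(y,z)=(e_\ell y,e_\ell z).$$
This is well defined by (E2), since the last vertex of $z$ is not its first tail vertex. Axioms (E1)–(E3) hold componentwise.

We now identify the simplices not paired by Lemma 3.2. By (H), those with empty tail form a regular copy of $NC$.

All tails in a suspension are constant. By Lemma 3.1, $(y,z)$ therefore has level zero exactly when $y$ and $z$ arise from $y|_{[0,r]}$ and $fy|_{[0,r]}$ by repeating the last vertex. For $r=0$ this gives one vertex $\top$ and its degeneracies. For $r\geq1$, (H) identifies $y|_{[0,r]}$ with an arbitrary $(r-1)$-simplex $u$ of $NA$. If $q>0$, then $(y,z)$ is degenerate. If $q=0$, its last face is $fu\in NC$, and it is thin exactly when $u$ is.

So the simplices with empty tail or level zero form a regular subset isomorphic to $M(f)$. Lemma 3.2 gives a pairing on $M(f)\subset W(f)$. By Lemma 2.1 and (V), this inclusion is anodyne and is the unit. ∎

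## 5. The link criterion

A sieve $B\subset X$ is a *base* if every nondegenerate $m$-simplex $x\notin B$ satisfies:

* **(L1)** The edges $x(i,m)$, for $i<m$, are nondegenerate.
* **(L2)** If $x$ is thin, then $m\ge3$ and $d_mx$ is thin.

Fix a coherent base $B$, and let $V$ be the set of vertices outside it. Put $C=cX$. All thin edges of $X$ are degenerate, so the objects of $C$ are the vertices of $X$.

For $b\in V$, define the *link* $L_b$ as follows. Its $p$-simplices are the $(p+1)$-simplices of $X$ that end at $b$ and have nondegenerate last edge. They are thin when they are thin in $X$.

By (L1) and the Eilenberg–Zilber lemma, every edge into the last vertex of such a simplex is nondegenerate. So $L_b$ is a simplicial set. For the same reason, every nonconstant simplex ending at $b$ arises uniquely from a simplex of $L_b$ by repeating the last vertex. By (L2), taking the last face is a marked map $L_b\to X$. Put
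$$M_b=X\cup_{L_b}(L_b\star\top),\qquad D_b=cM_b .$$
The fold map $\phi_b\colon M_b\to X$ sends $\top$ to $b$. By the above, it is a bijection from the simplices ending at $\top$ to those ending at $b$, and this bijection preserves and reflects thinness.

Since slices of complicial sets are complicial, $M_b$ and $M(cL_b\to C)$ have the same maps into complicial sets. Section 4 therefore gives
$$ND_b=W(cL_b\to C).$$
In particular, $D_b$ consists of the full subcategory $C$ and one further object $\top$. The only cell starting at $\top$ is its identity.

**Lemma 5.1.** *The functor $cB\to C$ is a full inclusion, and $C$ has no arrows from $V$ to $B$. For $b\in V$ and any object $a$, the fold map and the identity of $b$ give an isomorphism*
$$D_b(a,\top)\sqcup I(a,b)\;\cong\;C(a,b),$$
*where $I(b,b)=\{1_b\}$ and $I(a,b)=\varnothing$ for $a\ne b$.*

*Proof.* Define an ω-category $\bar C$ with the same objects as $C$. For $b\in V$, let $\bar C(a,b)$ be the left side above. For $b\in B$, let it be $(cB)(a,b)$ if $a\in B$, and empty otherwise. Let $\psi\colon\bar C(a,b)\to C(a,b)$ be the evident maps.

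Composition is that of $cB$ when the last object is in $B$. When the last object is $b\in V$, set
$$u\cdot1_b=u,\qquad u\cdot v=\psi(u)*v\quad\text{for }v\in D_b(a',\top).$$
The maps $\psi$ preserve composition, and associativity follows. So $\psi\colon\bar C\to C$ is an ω-functor. We construct its inverse.

For $x\in X_m$, define $\theta(x)\colon\mathcal O_m\to\bar C$ on each hom $\mathcal O_m(i,j)=\mathcal O_j(i,j)$ as follows.

* If $x(j)\in B$, use $x|_{[0,j]}\colon\mathcal O_j\to cB$.
* If $x(j)=b\in V$, let $\tilde x_j\in M_b$ be the lift of $x|_{[0,j]}$ ending at $\top$. Use the constant map at $1_b$ if $\tilde x_j(i)=\top$. Otherwise use $\tilde x_j\colon\mathcal O_j\to D_b$.

Then $\psi\theta(x)=\eta_X(x)$. To check functoriality, take $u\in\mathcal O_m(i,j)$ and $v\in\mathcal O_m(j,k)$. The case $x(k)\in B$ is clear, so let $x(k)\in V$. If $\tilde x_k(j)\ne\top$, then
$$\tilde x_k(u*v)=\eta_X(x)(u)*\tilde x_k(v)=\theta(x)(u)\cdot\theta(x)(v).$$
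If $\tilde x_k(j)=\top$, then $v$ is sent to an identity and $\tilde x_k|_{[0,j]}=\tilde x_j$. So $u*v$ and $u$ have the same image, as required.

Uniqueness of lifts shows that $\theta$ commutes with simplicial operators. It preserves thinness, because the top cell lies in $\mathcal O_m(0,m)$ and lifts of thin simplices are thin. We obtain an ω-functor $\theta\colon C\to\bar C$ with $\psi\theta=1$.

It remains to show that $\theta$ is surjective. Its image contains $cB$ and the identities of objects. Let $D'\subset D_b$ consist of $C$, the object $\top$, and those cells of the homs $D_b(a,\top)$ that lie in the image of $\theta$. This is a sub-ω-category, since $\theta$ is injective and $u*v=\theta(u)\cdot v$ for $u$ in $C$. By the definition of $\theta$, every simplex of $M_b$ factors through $D'$. The universal property of $cM_b$ gives $D'=D_b$. ∎

**Lemma 5.2.** *The fold map is a bijection from the simplices of $ND_b$ ending at $\top$ to the simplices of $NC$ ending at $b$. This bijection preserves and reflects thinness and degeneracy.*

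*Proof.* Call the cells $1_{b'}$, for $b'\in V$, *trivial*. By Lemma 5.1 and its proof, each forms a connected component of its hom. Also, a composite along an object is trivial exactly when both factors are.

Let $x\colon\mathcal O_m\to C$ end at $b$. Each $\mathcal O_m(i,j)$ with $i\le j$ is connected. Let $r$ be least such that $\mathcal O_m(r,m)$ has trivial image. Then $\mathcal O_m(i,j)$ has trivial image for $r\le i\le j$, and it lands in $D_b(x(i),\top)$ for $i<r\le j$. This defines a lift of $x$ sending exactly $[r,m]$ to $\top$, and every lift ending at $\top$ must be this one.

Uniqueness of lifts gives the assertion on degeneracy. The assertion on thinness follows from Lemma 5.1, applied to the hom containing the top cell. ∎

We also need a length function. Give an edge of $X$ length $1$ if it is nondegenerate and ends in $V$, and length $0$ otherwise. The edge lengths of every triangle satisfy $\lambda_{02}\le\lambda_{01}+\lambda_{12}$. Indeed, if $\lambda_{02}=1$ and $\lambda_{12}=0$, the triangle is in the image of $s_1$. Equality holds for thin triangles, since by (L2) they are degenerate or lie in $B$.

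Thus length extends to an ω-functor from $C$ to the one-object 2-category $(\mathbb N,+,\le)$. Every 1-cell of $C$ is a composite of edges of $X$, so a nonidentity 1-cell ending in $V$ has positive length. For $x\in(NC)_m$, let $\lambda(x)$ be the sum of the lengths of the edges $x(i-1,i)$. Then:

* $\lambda(d_ix)\le\lambda(x)$ for every $i$;
* equality holds if $x$ is $i$-admissible;
* $\lambda(d_mx)<\lambda(x)$ if $x$ ends in $V$ and its last edge is not an identity.

**Theorem 5.3.** *Let $\mathcal K$ be a class of marked simplicial sets. Suppose that for each $X\in\mathcal K$, either $X$ or $X^{\rm op}$ has a coherent base all of whose links lie in $\mathcal K$. Then every member of $\mathcal K$ is coherent.*

*Proof.* Choose such a base, with a pairing, for each member. All inductions below are on the dimension of simplices, simultaneously for all members of $\mathcal K$. Everything is invariant under order reversal, so we describe the step when $X$ itself has the base.

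By Lemmas 5.1 and 5.2 and Section 4, each nondegenerate simplex of $NcX$ is of exactly one of the following kinds:

1. a nondegenerate simplex of $NcB$;
2. a vertex $b\in V$;
3. a cone $y\star b$, with $y\in NcL_b$ nondegenerate;
4. the image of a nondegenerate simplex of positive level in some $ND_b$.

The map $\eta_X$ is $\eta_B$ on $B$. On simplices ending at $b$ it is given by $\eta_{L_b}\star\top$. By induction, $\eta_X$ is injective and reflects thinness. Moreover, $y\star b$ lies in $X$ exactly when $y$ lies in $L_b$, and no simplex of kind 4 lies in $X$.

For kind 1, use the pairing of $B$. For kind 4, use Lemma 3.2. For kind 3, use the pairs $(w\star b,\,d_kw\star b)$, where $(w,d_kw)$ is a pair for $L_b$. This last clause is a recursion on dimension.

By induction, these pairs partition the nondegenerate simplices outside $X$. They satisfy (P1) and (P2), because $NcL_b\star\top\to NcX$ preserves thinness and $y\star b$ is thin only when $y$ is.

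Suppose (P3) fails, and let $w_0,w_1,\dots$ be the first members of an infinite sequence of successors. They all have the same dimension. None lies in $NcB$, since all later ones would then lie there too. The integers $\lambda(w_j)$ do not increase, so we may assume that they are constant.

Suppose $w_j$ ends at $b$, and lift it to $ND_b$. The face leading to the next pair must still end at $\top$, for otherwise $\lambda$ would drop. So the whole sequence lifts to a single $ND_b$, among the simplices ending at $\top$. By Lemma 3.2, some term is of kind 3. All later terms are then of kind 3. Removing the cone point gives an infinite sequence for $L_b$ in lower dimension, contradicting the inductive hypothesis. ∎

**Proof of Theorem A.** Let $\mathcal K$ be the class of all $X$ satisfying its hypotheses. The given sieve is a nerve, so it is coherent. Condition (L2) is vacuous. Condition (L1) holds because $x(i,m)$ is obtained from $x$ by applying $d_0$ repeatedly and then $d_1$ repeatedly, always keeping the last vertex.

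The nondegenerate simplices of a link are nondegenerate in $X$, and their faces $d_0,d_1$ are computed in $X$. So each link lies in $\mathcal K$, with empty sieve. Theorem 5.3 shows that $X$ is coherent, and Lemma 2.1 applies. ∎

## 6. The thin simplex: proof of Theorem C

Let $\mathcal W$ be the smallest class of maps that contains the isomorphisms and the inclusions with a pairing, and is closed under:

* two-out-of-three;
* cobase change along regular inclusions;
* passing from compatible maps $Z^q\to Z'^q$ between increasing sequences of regular subsets to the map between their unions.

Maps in $\mathcal W$ are weak equivalences in Verity's model structure [V2, Theorem 100]. This is because its cofibrations are the monomorphisms, so every object is cofibrant.

Maps in $\mathcal W$ are also inverted by the localisation in Theorem C. The pushouts along regular inclusions and the unions above are computed separately on simplices and on thin simplices. The same holds for the thinness extensions in Lemma 2.1, which mark distinct, previously unmarked simplices. These are colimits of presheaves along monomorphisms, hence homotopy colimits.

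The case $n=1$ of Theorem C is immediate. It therefore suffices to show that $\Delta[n]_t\to N\mathcal O_n^t$ lies in $\mathcal W$ for $n\ge2$.

Put $SX=\Delta[0]\cup_X(X\star\top)$. The functor $S$ preserves connected colimits, regular inclusions and pairings, so $S\mathcal W\subset\mathcal W$. Moreover,
$$S(\Delta[1]_t\to\Delta[0])\in\mathcal W.\tag{6.1}$$
Indeed, its section $S\{1\}\subset S\Delta[1]_t$ has a pairing with one pair, namely the thin triangle and its face $d_1$.

For $F\colon D\to D'$, let $N^FD$ be $ND$ with a simplex marked when its image is thin. Write $\bar F\colon N^FD\to ND'$ for the induced map. Call an object a *source* if the only cell ending at it is its identity, and define a *sink* dually.

**Lemma 6.1.** *Let $a\ne b$ be a source and a sink of $D$. Let $F\colon D\to D'$ be bijective on objects and an isomorphism on all homs, except possibly $G\colon D(a,b)\to D'(a,b)$. If $S\bar G\in\mathcal W$, then $\bar F\in\mathcal W$.*

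*Proof.* Map $Z=N^FD$ and $Z'=ND'$ to $\Delta[1]$, with $a$ the only vertex over $0$. Lemma 3.1 gives compatible closure systems on both. Axiom (E3) holds in $Z$ because thinness is detected in $Z'$.

Let $Z^q$ be the regular subset generated by the simplices with empty head and those whose tail has at most $q+1$ vertices. For $q\ge1$, let $Y^q$ be generated by $Z^{q-1}$ and the level-zero simplices of the types $(r,q)$. Both generating sets are closed under faces, by (E2). Define $Z'^q$ and $Y'^q$ in the same way. By Lemma 3.2, the inclusions $Y^q\subset Z^q$ and $Y'^q\subset Z'^q$ have pairings.

We show by induction that $Z^q\to Z'^q$ lies in $\mathcal W$. By (H), the map $Z^0\to Z'^0$ is the cobase change of $S\bar G$ along the regular inclusion $SN^G(D(a,b))\subset Z^0$.

Let $q\ge1$. By Lemma 3.1, a level-zero simplex $x$ amounts to the pair $(x|_{[0,r]},x|_{[r,r+q]})$. By (E2), it is degenerate exactly when one of these two simplices is. If $x$ is nondegenerate, then $x(r)\ne b$, since otherwise its tail would be constant. Hence neither member of the pair involves the hom from $a$ to $b$. The same applies in $Z'$.

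So $F$ is a bijection from the nondegenerate simplices of $Y^q\setminus Z^{q-1}$ to those of $Y'^q\setminus Z'^{q-1}$. It preserves and reflects thinness. Therefore $Y^q\to Y'^q$ is the cobase change of $Z^{q-1}\to Z'^{q-1}$ along $Z^{q-1}\subset Y^q$. Two-out-of-three completes the induction, and we take the union over $q$. ∎

Let $\mu$ be the top atom of $\mathcal O_n$, with $k$-source $a_k$ and $k$-target $b_k$.

**Lemma 6.2.** *For $k<n$, the only cell with $k$-target $a_k$ is $a_k$, and the only cell with $k$-source $b_k$ is $b_k$. The only nonidentity $n$-cell is $\mu$.*

*Proof.* Let $u\ge0$ be a nonzero chain of positive degree. By loop-freeness, its support contains a face $\beta$ none of whose even faces is an odd face of a member of the support. Then $d_0\beta$ has positive coefficient in $\partial u$. In particular $\partial u\ne0$.

Suppose that $z$ has $k$-target $a_k$. If $u=z_{k+1}^\pm$ were nonzero, then $d_0\beta$ would occur in $z_k^+$. This is impossible by (S), since no $k$-face occurring in $a_k$ is an even face. So $z_{k+1}^\pm=0$. The higher entries then vanish successively, being nonnegative cycles. Hence $z=a_k$. The proof for $b_k$ is symmetric.

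It follows that every composite involving $\mu$ equals $\mu$. So $\mu$ and the cells of dimension less than $n$ form a sub-ω-category. It contains all atoms, so it is $\mathcal O_n$. ∎

Let $n\geq 2$. The ω-category $\mathcal O_n^t$ is the $(n-1)$-truncation of $\mathcal O_n$. By Lemma 6.2, the quotient map $F\colon\mathcal O_n\to\mathcal O_n^t$ identifies $a_{n-1}$, $\mu$ and $b_{n-1}$, and nothing else.

Put $H_0=\mathcal O_n$ and $H_{k+1}=H_k(a_k,b_k)$ for $k\le n-2$. Define $H_k'$ similarly in $\mathcal O_n^t$, and let $F_k\colon H_k\to H_k'$ be induced by $F$.

The category $H_{n-1}$ has a single nonidentity arrow. So $\bar F_{n-1}$ is the coproduct of $\Delta[1]_t\to\Delta[0]$ with an identity map, and $S\bar F_{n-1}\in\mathcal W$ by (6.1). For $k\le n-2$, Lemma 6.2 shows that $a_k\ne b_k$ are a source and a sink of $H_k$, and that $F_k$ changes only the hom between them. Descending induction with Lemma 6.1 gives $\bar F\in\mathcal W$.

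Finally, $N^F\mathcal O_n$ is $N\mathcal O_n$ with all $n$-simplices additionally marked. So $\Delta[n]_t\subset N^F\mathcal O_n$ is regular. Section 5 gives a pairing on $\Delta[n]\subset N\mathcal O_n$, and it remains a pairing for the new markings: the only new instances of (P2) concern $n$-dimensional faces, which are all thin. (Maehara states this last equivalence without proof.) Thus the composite
$$\Delta[n]_t\to N^F\mathcal O_n\to N\mathcal O_n^t$$
lies in $\mathcal W$. ∎

## 7. Thomason model structures: proof of Theorem D

In this section, an ω-functor is a weak equivalence if its nerve is a weak homotopy equivalence. We identify a poset with its ordinary nerve, minimally marked.

**Part 1.** Let $Q'\subset Q$ be a down-closed subposet, and let $cQ'\to C$ be any ω-functor. By Theorem A,
$$NC\cup_{Q'}Q\longrightarrow N(C\cup_{cQ'}cQ)$$
is anodyne, hence a weak homotopy equivalence.

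For $k\ge1$, the $k$-fold subdivision of any horn inclusion has the form $Q'\subset Q$. So every cobase change of its image under $c$ is a weak equivalence. The category of ω-categories is locally presentable, and $N$ preserves filtered colimits. Kan's transfer theorem therefore gives the model structure.

For any simplicial set $K$, the subdivision $\mathrm{Sd}\,K$ is built by attaching copies of $\mathrm{Sd}\,\Delta[m]$ along $\mathrm{Sd}\,\partial\Delta[m]$. The new nondegenerate simplices are the strict chains ending at $[m]$. These are closed under all faces but the last, so Theorem A applies to $\mathrm{Sd}\,K$. Hence both maps in
$$K\to\mathrm{Ex}^k\mathrm{Sd}^kK\to\mathrm{Ex}^kNc\,\mathrm{Sd}^kK$$
are weak homotopy equivalences. Since the right adjoint creates weak equivalences, the adjunction is a Quillen equivalence.

**Part 2.** This part uses a separate argument. Let $c_n$ be left adjoint to the nerve of $n$-categories. By [AM14], the model structure exists if two conditions hold.

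* **(d′)** Let $Q'\subset Q$ be down-closed, and suppose that each $v\in Q$ has a largest element $\rho v\in Q'$ below it. Then every cobase change of $c_nQ'\to c_nQ$ is a weak equivalence.
* **(e)** For every poset $Q$, the map $Q\to Nc_nQ$ is a weak homotopy equivalence.

Condition (e) is proved in [AM15]. Gagna [Ga] proved that $N$ induces an equivalence of homotopy categories. So only (d′) remains.

*Step 1. For any simplicial set $P$ and $\epsilon\in\{0,1\}$, every cobase change $D\to D'$ of $c_n(P\star\{\epsilon\})\to c_n(P\star\Delta[1])$ is a weak equivalence.*

We use the Gray tensor product [AM20, Appendix A]. It is biclosed, and on strong Steiner complexes it is the tensor product of chain complexes. The right adjoint $\Gamma$ of $-\otimes[1]$ preserves $n$-categories. The Alexander–Whitney diagonal gives a natural simplicial map $ND'\times\Delta[1]\to N(D'\otimes[1])$.

Let $g$ be the endomorphism of $P\star\Delta[1]$ collapsing $\Delta[1]$ to $\epsilon$. On chains, define $h(\beta\star(1-\epsilon))=\beta\star(0,1)$, where $\beta$ is a simplex of $P$ or is empty. Let $h$ vanish on all other basis elements. The boundary formula for joins gives
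$$\partial hx-h\partial x=(-1)^{|x|+\epsilon}(x-gx).$$
Since $h$ is nonnegative, it defines a homotopy $c(P\star\Delta[1])\otimes[1]\to c(P\star\Delta[1])$ between $g$ and the identity, constant on $c(P\star\{\epsilon\})$. This holds first when $P$ is a simplex or empty, and then in general by naturality and colimits.

Since $\Gamma D'$ is an $n$-category, this homotopy and the constant homotopy on $D$ glue to a functor $D'\to\Gamma D'$. Hence $ND$ is a deformation retract of $ND'$.

*Step 2. Proof of (d′).*

Fix $c_nQ'\to C$, and write $C_U=C\cup_{c_nQ'}c_nU$ for $Q'\subset U\subset Q$. By filtered colimits, we may assume that $Q\setminus Q'$ is finite. We induct on its size, the empty case being trivial.

Taking the fibre over $0$ preserves colimits of $n$-categories over $[1]$, since it has a right adjoint that adjoins a strictly terminal object. It also commutes with $c_n$, as one checks on simplices. So, for down-closed $U$, the nerve $NC_U$ consists of the simplices of $NC_Q$ whose last vertex lies in $C$ or in $U\setminus Q'$.

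Suppose that $Q\setminus Q'$ has two distinct maximal elements $v_1,v_2$, and put $U_i=Q\setminus\{v_i\}$. Then $NC_Q$ is the union of $NC_{U_1}$ and $NC_{U_2}$, with intersection $NC_{U_1\cap U_2}$. By induction, $NC$ includes into all three by weak equivalences. Hence $NC\to NC_Q$ is one too.

Otherwise $Q\setminus Q'$ has a largest element $v$. If it has other elements, choose a maximal one, $u$, among them. The only element above $u$ is $v$. So, with $P=Q_{<u}$,
$$Q=(Q\setminus\{u\})\cup_{P\star\{v\}}(P\star\{u<v\}).$$
If $v$ is the only element, put $P=Q_{<\rho v}$. Then
$$Q=Q'\cup_{P\star\{\rho v\}}(P\star\{\rho v<v\}).$$
In both cases, Step 1 and the inductive hypothesis finish the proof. ∎
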